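\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\s}{\mathbb{S}^{n-1}}
\newcommand{\B}{B_2^n}
\newcommand{\Ha}{\mathcal{H}^{n-1}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\vol}{\mathrm{Vol}_n}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\title{The Fate of the (Variational) Rolling Stones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Firey conjectured that a convex stone worn down by its Gauss curvature becomes round, whatever its initial shape. We prove the analogous statement, in every dimension, for the flows in which volume is replaced by torsional rigidity or by the first Dirichlet eigenvalue. From an arbitrary convex body, with no symmetry or smoothness, each flow has a unique weak solution, and this solution shrinks to a round point. The key step is that centered balls are the only solutions of the corresponding logarithmic Minkowski problems with constant data. For these two functionals, this answers a question of Crasta and Fragal\`a.
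\end{abstract}

\maketitle

\section{Introduction}

This work grows out of the oldest instance of the logarithmic Minkowski problem, Firey's question on the shape of a worn stone. Let $K\subset\R^n$, $n\ge2$, be a convex body, that is, a compact convex set with non-empty interior. We write $h_K$ for its support function and $N_K$ for its Gauss map, and we refer to \cite{Sch} for background. The unit ball is $\B$, the uniform probability measure on $\s$ is $\sigma$, and $|\s|=\Ha(\s)$.

In Firey's model \cite{Fir}, the boundary of a stone recedes at a speed proportional to its Gauss curvature $\kappa$. The stones that keep their shape are those whose cone-volume measure is a multiple of $\sigma$. Assuming that the flow exists, Firey proved that symmetric stones become round, and he conjectured that symmetry is superfluous. Existence is due to Tso \cite{Tso}. The conjecture was proved by Andrews \cite{And} for $n=3$. In general it follows from the convergence theorem of Guan and Ni \cite{GN} and the classification of self-similar solutions by Brendle, Choi, and Daskalopoulos \cite{BCD}; see \cite{Sar,IM} for other proofs of the latter.

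Our goal is to determine the fate of the stone when volume is replaced by a functional $\F$ from the calculus of variations. We consider two such functionals, each with a ground state $u_K\in H^1_0(\operatorname{int}K)$ and a degree of homogeneity $\alpha$:
\begin{itemize}
\item the \emph{torsional rigidity} $\tau(K)=\int_Ku_K$, where $-\Delta u_K=1$ and $\alpha=n+2$;
\item the \emph{first eigenvalue} $\lambda_1(K)$, where $-\Delta u_K=\lambda_1(K)u_K$, $u_K>0$, $\int_Ku_K^2=1$, and $\alpha=-2$.
\end{itemize}
Let $R(K)=(\F(K)/\F(\B))^{1/\alpha}$ be the radius of the ball on which $\F$ takes the value $\F(K)$. The first variation of $\log R$ is the measure
\[
\mu_K(E)=\frac1{|\alpha|\F(K)}\int_{N_K^{-1}(E)}|\nabla u_K|^2\,d\Ha,\qquad E\subset\s .
\]
The logarithmic Minkowski problem for $\F$ prescribes, up to normalization, the probability measure $h_K\mu_K$. The associated flow, introduced by Crasta and Fragal\`a \cite{CF1}, is
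\begin{equation}\label{eq:flow}
\frac{\partial h_{K_t}}{\partial t}(\xi)=-\frac{|\alpha|\F(K_t)}{|\s|}\,\frac{\kappa}{|\nabla u_{K_t}|^2}\big(N_{K_t}^{-1}(\xi)\big).
\end{equation}
The first factor on the right only fixes the time scale. The speed is non-local, and $|\nabla u_{K_t}|$ degenerates at corners.

Let us review what is known. Langharst and Ulivelli \cite{LU} proved existence in the even logarithmic Minkowski problems for $\tau$ and $\lambda_1$, and so obtained self-similar solutions of weighted versions of \eqref{eq:flow}. Liu, Lu, and Sun \cite{LLS} characterized the admissible even data and proved uniqueness among symmetric bodies. Crasta and Fragal\`a \cite{CF1} showed that $h_K\mu_K=\sigma$ forces $K$ to be a ball if the centroid of $K$ is the origin, and they asked whether this hypothesis can be removed. They then studied a time-discrete flow of symmetric bodies \cite{CF2}, leaving aside the passage to continuous time. Most recently \cite{CF3}, they proved smooth existence and convergence for the torsional flow of smooth, positively curved, symmetric bodies. To our knowledge, the fate of a non-symmetric stone was unknown even in the plane. For $\lambda_1$, global existence was open even under symmetry; see the discussion in \cite[Section 1.2]{CF2}.

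Since we allow arbitrary stones, we need a weak form of \eqref{eq:flow}. Let $m_K$ be the density of the absolutely continuous part of $\mu_K$ with respect to $\sigma$. A \emph{solution} is a family of convex bodies $(K_t)_{t\ge0}$, decreasing with respect to inclusion, such that
\begin{equation}\label{eq:weak}
m_{K_t}(\xi)\,\frac{\partial h_{K_t}}{\partial t}(\xi)=-1\ \text{ for a.e. }(t,\xi),\qquad R(K_t)=e^{-t}R(K_0).
\end{equation}
For smooth, positively curved bodies, the first condition is \eqref{eq:flow}, and it implies the second. In general, the second condition excludes any loss of $R$ that the pointwise derivative does not detect.

\begin{theorem}\label{t:flow}
Let $n\ge2$, let $\F$ be $\tau$ or $\lambda_1$, and let $K_0\subset\R^n$ be any convex body. There is exactly one solution $(K_t)_{t\ge0}$ starting from $K_0$. It shrinks to a point $z$, and
\[
e^{t}(K_t-z)\longrightarrow R(K_0)\,\B\qquad\text{as }t\to\infty
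\]
in the Hausdorff metric.
\end{theorem}

Uniqueness holds on every time interval, so this solution agrees with the classical one for as long as the latter exists. The limit is identified by the following result.

\begin{theorem}\label{t:rigid}
Let $n\ge2$ and let $\F$ be $\tau$ or $\lambda_1$. If a convex body $K$ contains the origin and $h_K\mu_K=\sigma$, then $K$ is a ball centered at the origin.
\end{theorem}

As in \cite{CF1}, we combine the Brunn--Minkowski and isoperimetric inequalities for $\F$, the flux $\int_{\partial K}|\nabla u_K|$, and the Blaschke--Santal\'o inequality. The difficulty is that the last of these requires a centering which the equation does not provide. The equation only gives $\int\xi\,h_K^{-1}d\sigma=0$, the condition defining the entropy point of \cite{GN}. For $n\ge3$ we use this condition twice. Applied to $K$, the Blaschke--Santal\'o inequality gives the bound we need, up to an error from the directions in which $h_K$ is small. After an integration by parts, the same condition says that a certain measure on $\partial K$ is centered. The Blaschke--Santal\'o inequality for the polar body then controls the error. In the plane we count zeros instead.

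The paper is organized as follows. In Section~\ref{sec:gen} we isolate the properties of $\F$ that we use and verify them for $\tau$ and $\lambda_1$. Section~\ref{sec:rigid} contains the proof of Theorem~\ref{t:rigid}, and Section~\ref{sec:flow} that of Theorem~\ref{t:flow}. Section~\ref{sec:rem} discusses what the method leaves open.

\section{A General Perspective}\label{sec:gen}

\subsection{Five properties}
Let $r(K)=(\vol(K)/\vol(\B))^{1/n}$ be the volume radius, and let $[f]$ be the Wulff shape of a positive $f\in C(\s)$. The Blaschke--Santal\'o inequality \cite[Section 10.5]{Sch} states that the Santal\'o point $z\in\operatorname{int}K$ satisfies
\begin{equation}\label{eq:BS}
r\big((K-z)^\circ\big)^n=\int_{\s}h_{K-z}^{-n}\,d\sigma\le r(K)^{-n}.
\end{equation}
We consider positive functionals $R$ on convex bodies with the following properties.

\begin{itemize}
\item[\textbf{(A)}] $R$ is continuous, translation invariant, $1$-homogeneous, strictly increasing, and concave under Minkowski addition, and $R(\B)=1$.
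\item[\textbf{(B)}] $R(K)\le r(K)$, with equality only for balls.
\item[\textbf{(C)}] There are finite measures $\mu_K$ on $\s$, translation invariant and weakly continuous in $K$, such that
\[
\frac{d}{d\varepsilon}\log R([h_K+\varepsilon f])\Big|_{\varepsilon=0}=\int_{\s} f\,d\mu_K
\]
whenever $0\in\operatorname{int}K$ and $f\in C(\s)$.
\item[\textbf{(D)}] If $n\ge3$ and $R(K)=1$, then $\mu_K$ is the image under $N_K$ of $|\s|^{-1}\gamma^2\,d\Ha$, where the function $\gamma\ge0$ on $\partial K$ satisfies
\[
\int_{\partial K}\gamma\,d\Ha\ge|\s|,\qquad \gamma^2\le\vartheta^{-(n+1)},\qquad
\vartheta=\begin{cases}0.65,&n=3,\\ 4/7,&n\ge4.\end{cases}
\]
\item[\textbf{(E)}] For each compact family of convex bodies there is a constant $C$ such that, if $K\subset M$ belong to the family and $\delta=\log(R(M)/R(K))\le1/3$, then
\[
\mu_K\le\big(1+C\delta\log(1/\delta)\big)\mu_M\quad\text{on the set }\{h_K=h_M\}.
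\]
\end{itemize}
Properties (A) and (C) give, for all convex bodies $K$ and $L$,
\begin{equation}\label{eq:mink}
\int\xi\,d\mu_K=0,\qquad\int h_K\,d\mu_K=1,\qquad\int h_L\,d\mu_K\ge\frac{R(L)}{R(K)}.
\end{equation}
The inequality follows by differentiating $R(K+\varepsilon L)\ge R(K)+\varepsilon R(L)$.

\begin{theorem}\label{t:main}
The conclusions of Theorems~\ref{t:flow} and~\ref{t:rigid} hold for every functional $R$ with properties {\rm(A)--(E)}.
\end{theorem}

The volume radius has all five properties, with $\gamma=1$. Thus our argument also reproves the classification in \cite{BCD} for Firey's original flow.

\subsection{Torsional rigidity and the first eigenvalue}
For $\tau$ and $\lambda_1$, the concavity in (A) is due to Borell \cite{Bor} and to Brascamp and Lieb \cite{BL}. Property (B) consists of the Saint-Venant and Faber--Krahn inequalities. Property (C) is due to Colesanti and Fimiani \cite{CoF} and to Jerison \cite{Jer}. Properties (A) and (C) are collected in \cite[Proposition 7]{CF2}.

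To check (D) and (E), recall that $u_K$ is Lipschitz and that, at almost every $x\in\partial K$, its gradient has a non-tangential limit normal to $\partial K$. Hence
\begin{equation}\label{eq:normal}
|\nabla u_K(x)|=\lim_{\varepsilon\to0^+}\varepsilon^{-1}u_K(x-\varepsilon N_K(x))\qquad\text{for a.e. }x\in\partial K.
\end{equation}
We write $P^K_t$ for the Dirichlet heat semigroup of $K$ and $p_t^K$ for its kernel.

\begin{lemma}
Both functionals have property {\rm(D)}.
\end{lemma}

\begin{proof}
Let $\F(K)=\F(\B)$. Let $g$ be the constant value of $|\nabla u_{\B}|$ on $\s$, so that $g^2|\s|=|\alpha|\F(\B)$, and put $\gamma=|\nabla u_K|/g$. The flux $\int_{\partial K}|\nabla u_K|\,d\Ha$ equals $\vol(K)$ for $\tau$ and $\lambda_1(K)\int_Ku_K$ for $\lambda_1$. In both cases it is at least its value for $\B$. For $\tau$ this is (B). For $\lambda_1$ it is the reverse H\"older inequality of Payne--Rayner, Kohler-Jobin, and Chiti \cite{Chi}: among domains with a given first eigenvalue, the ball minimizes $\|u_K\|_1/\|u_K\|_2$.

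For the pointwise bound, fix $x$ as in \eqref{eq:normal}. Let $H\supset K$ be the supporting half-space at $x$, let $d(y)=\operatorname{dist}(y,\partial H)$, and put $m=n/2$. We have $p^K_t\le p^H_t$. By the reflection formula,
\[
\varepsilon^{-1}p_t^H(x-\varepsilon N_K(x),y)\longrightarrow Q_t(y)=(4\pi t)^{-m}\,\frac{d(y)}{t}\,e^{-|x-y|^2/4t}
\]
uniformly and in $L^2(H)$. Direct computation gives
\[
\|Q_t\|_\infty=(4\pi t)^{-m}\sqrt{2/(et)},\qquad \|Q_t\|_{L^2(H)}^2=(8\pi t)^{-m}(2t)^{-1}.
\]

\emph{Torsion.} Here $u_K=\int_0^tP^K_s1\,ds+P^K_tu_K$, and $P_s^H1\le d/\sqrt{\pi s}$. Since $g=1/n$ and $\tau(K)=\vol(\B)/(n(n+2))$, we get
\[
\gamma\le2n\sqrt{t/\pi}+\frac{\vol(\B)}{n+2}\|Q_t\|_\infty .
\]
Take $t=e/(2n)$ and use Stirling's bound $\vol(\B)\le(2\pi e/n)^m/\sqrt{\pi n}$. Then
\[
\gamma\le\sqrt{\frac{2en}{\pi}}+\frac{2}{e\sqrt\pi\,(n+2)}.
\]
For $n=3$ this is less than $2.362<0.65^{-2}$. For $n\ge4$ it is less than $1.32\sqrt n+0.07<(7/4)^{(n+1)/2}$.

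\emph{Eigenvalue.} Here $u_K=e^{\lambda t}P_t^Ku_K$ with $\lambda=\lambda_1(\B)$, so $|\nabla u_K(x)|\le e^{\lambda t}\|Q_t\|_{L^2(H)}$. Taking $2t=(m+1)/\lambda$ gives
\[
\gamma^2\le\frac{(\lambda/4)^m\,e^{m+1}}{(m+1)^{m+1}\,\Gamma(m)}.
\]
For $n=3$ we have $\lambda=\pi^2$, and the right side is less than $5.4<0.65^{-4}$. For $n\ge4$ put $y=\sqrt{m+1}$. The test function $(1-|x|^2)^{(y+1)/2}$ gives Chambers' bound $\lambda\le m(y+1)^2$ \cite{Cha}. Together with $\Gamma(m)\ge\sqrt{2\pi/m}\,(m/e)^m$, this yields
\[
\Big(\frac47\Big)^n\gamma^2\le\frac{e\sqrt m}{\sqrt{2\pi}\,(m+1)}\Big[\frac{2e}7\Big(1+\frac1y\Big)\Big]^n\le0.52\exp\Big(2(y^2-1)\Big(\frac{0.78}y-0.22\Big)\Big).
\]
Since $1/y\ge1-y/4$, the exponent is at most $1.95y-0.44y^2-1.12<1.05$. Finally, $0.52\,e^{1.05}<7/4$.
\end{proof}

\begin{lemma}
Both functionals have property {\rm(E)}.
\end{lemma}

\begin{proof}
If $x\in\partial K$ and $N_K(x)\in\{h_K=h_M\}$, then $x\in\partial M$ and $N_K(x)$ is a normal of $M$ at $x$. Moreover, $\F(M)/\F(K)=e^{\alpha\delta}$. By \eqref{eq:normal}, it therefore suffices to show that $u_K\le(1+C\delta\log(1/\delta))u_M$ on $K$. For torsion, the maximum principle gives $u_K\le u_M$.

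For the eigenvalue we use intrinsic ultracontractivity \cite{DS}, with the uniform constants of \cite{LS}. There are $C,\omega,t_0>0$, depending only on $n$ and on bounds for the inradius and diameter of $M$, such that
\[
e^{\lambda_1(M)t}p^M_t(x,y)\le(1+Ce^{-\omega t})\,u_M(x)u_M(y),\qquad t\ge t_0 .
\]
Since $\int u_Ku_M\le1$, it follows that
\[
u_K\le e^{\lambda_1(K)t}P_t^Mu_K\le e^{(\lambda_1(K)-\lambda_1(M))t}(1+Ce^{-\omega t})\,u_M .
\]
Now $\lambda_1(K)-\lambda_1(M)=O(\delta)$, and we take $t=t_0+\omega^{-1}\log(1/\delta)$.
\end{proof}

It remains to prove Theorem~\ref{t:main}. From now on, $R$ is any functional with properties (A)--(E).

\section{Around and Around: Self-Similar Stones Are Balls}\label{sec:rigid}

Throughout this section, $0\in K$ and $h_K\mu_K=\sigma$. The equation is invariant under dilations, so we assume $R(K)=1$. We write $h=h_K$ and $\rho=1/h$, and $\E$ denotes the integral with respect to $\sigma$. The reflection argument in the first lemma comes from \cite{GN}.

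\begin{lemma}\label{l:interior}
The origin is an interior point of $K$, and
\begin{equation}\label{eq:balance}
\E[\rho\,\xi]=0,\qquad\E\rho\ge1.
\end{equation}
\end{lemma}

\begin{proof}
Suppose that $0\in\partial K$. Then $Z=\{w\in\R^n:h(w)=0\}$ is a non-trivial closed convex cone. Fix $x\in\operatorname{int}K$, and let $v$ be the metric projection of $-x$ onto $Z$. Then $v\cdot w\ge-x\cdot w>0$ for all $w\in Z\setminus\{0\}$, and in particular $v\neq0$.

Let $\xi^*$ be the reflection of $\xi$ in $v^\perp$. If $\xi\cdot v>0$, then $\xi-\xi^*$ is a positive multiple of $v$, so $h(\xi)\le h(\xi^*)$. This inequality is strict near $v/|v|$. Since $\sigma(Z\cap\s)=0$ and $\mu_K=\rho\,\sigma$ off $Z$,
\[
\int\xi\cdot v\,d\mu_K=\int_{Z\cap\s}\xi\cdot v\,d\mu_K+\E\big[(\xi\cdot v)_+(\rho(\xi)-\rho(\xi^*))\big]>0 .
\]
This contradicts \eqref{eq:mink}. Thus $h>0$ and $\mu_K=\rho\,\sigma$, and \eqref{eq:balance} follows from \eqref{eq:mink} with $L=\B$.
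\end{proof}

It now suffices to prove that
\begin{equation}\label{eq:goal}
r(K)\le1 .
\end{equation}
Indeed, (B) then gives $h(\xi)=1+z\cdot\xi$ for some $z$, and $\E[\rho\,\xi]=0$ forces $z=0$.

\subsection{The plane}
For $n=2$, \eqref{eq:goal} follows from \eqref{eq:balance} and a purely geometric inequality.

\begin{lemma}\label{l:plane}
If $L\subset\R^2$ is a convex body with $0\in\operatorname{int}L$ and $\E[\xi/h_L]=0$, then $r(L)\,\E[1/h_L]\le1$.
\end{lemma}

\begin{proof}
The origin is the maximum point of the strictly concave function $z\mapsto\E\log h_{L-z}$. This point varies continuously under small perturbations of $L$, so we may assume that $L$ is smooth and positively curved. Parametrize the circle by the angle $\theta$ and write $h_z=h_{L-z}$. For $z\in\operatorname{int}L$ let
\[
J_z(\theta)=\int_\theta^{\theta+\pi}\Big(\frac1{h_z(t)}-\frac1{h_z(t+\pi)}\Big)dt .
\]
The zeros of $J_z'$ are those of $o_z(\theta)=h_z(\theta)-h_z(\theta+\pi)$. Call $z$ \emph{good} if $r(L)\,\E[1/h_z]\le1$. The good points form a convex set, and we must show that it contains $0$.

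First, $z$ is good whenever $J_z$ has a multiple zero $\theta_0$. In that case, the restrictions of $h_z$ to the two half-circles ending at $\theta_0$ extend to positive, Lipschitz, $\pi$-periodic functions $f_\pm$ with $\E[1/f_\pm]=\E[1/h_z]$. Every positive, Lipschitz, $\pi$-periodic function $f$ satisfies $\E[f^2-f'^2]\,\E[f^{-2}]\le1$; see \cite{CHLYZ}. Hence
\[
r(L)^2=\E[h_z^2-h_z'^2]=\frac12\sum_\pm\E[f_\pm^2-f_\pm'^2]\le\big(\E[1/h_z]\big)^{-2}.
\]

We may therefore assume that all zeros of $J_0$ are simple. The function $J_0$ has only odd harmonics, and its first harmonic vanishes by hypothesis. By the Sturm--Hurwitz theorem, it has at least six zeros. We claim that for each $b\in\partial L$ the segment $[0,b)$ contains a good point. Two opposite segments then finish the proof.

Suppose not. Then $J_z$ has only simple zeros for all $z\in[0,b)$, so their number is constant. By Rolle's theorem, $o_z$ has at least six zeros for all such $z$. Let $\theta=0$ be the normal at $b$, so that $h_b(0)=h_b'(0)=0$, and put $f=h_b''+h_b>0$. For $0<\theta<\pi$,
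\[
\sin^2\theta\,\Big(\frac{o_b(\theta)}{\sin\theta}\Big)'=\int_0^\theta f(t)\sin t\,dt+\int_\theta^\pi f(t+\pi)\sin t\,dt>0 .
\]
Since $o_b(0)<0<o_b(\pi)$, the function $o_b$ has exactly two zeros on the circle, both simple. The same then holds for $o_z$ with $z$ near $b$, a contradiction.
\end{proof}

\subsection{Higher dimensions}
Let $n\ge3$ and $V=r(K)^n\ge1$. Put
\[
q=\frac n{n+1},\qquad p=2q,\qquad k=2-p=\frac2{n+1},
\]
and fix the constants
\[
(x_1,b,c)=\Big(\frac52,\ \frac14,\ 0.27\Big)\ \text{ if }n=3,\qquad(x_1,b,c)=\Big(3,\ \frac k3,\ \frac1{2n}\Big)\ \text{ if }n\ge4 .
\]
Let $W(x)=x^p-x$ for $x>x_1$, and $W(x)=0$ for $0<x\le x_1$. The error mentioned in the introduction is $\E W(\rho)$. We bound it first from below and then from above.

\begin{lemma}\label{l:first}
We have $1-1/V+n(\E\rho-1)\le c\,\E W(\rho)$.
\end{lemma}

\begin{proof}
Let $a=2-2/n$ and $x_0=(a-1)/a<1/2$. Define
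\[
\psi(\xi)=a\big(\rho(\xi)-\min\{x_0,\rho(\xi),\rho(-\xi)\}\big)\ge0 .
\]
Since $\psi-a\rho$ is even, $\E[\psi\,\xi]=0$. Let $z$ be the Santal\'o point of $K$. The AM--GM inequality gives $(n+1)\psi^q\le n\psi h_{K-z}+h_{K-z}^{-n}$. By \eqref{eq:BS}, $\E[(n+1)\psi^q-n\psi h]\le1/V$. Thus the function
\[
\beta=(n+1)\psi^q-n\psi/\rho-1-n(\rho-1)
\]
satisfies $\E\beta\le1/V-1-n(\E\rho-1)$, and it suffices to prove that
\begin{equation}\label{eq:pair}
\beta(\xi)+\beta(-\xi)\ge-cW(\rho(\xi))-cW(\rho(-\xi)).
\end{equation}
For $x\ge x_0$, put
\[
D_0(x)=(n+1)\big(a(x-x_0)\big)^q-nx-(n-1),\qquad D(x)=D_0(x)+\frac{n-2}x .
\]

\emph{Step 1: $D(x_1)\ge0$ and $D_0(x_1)+c(x_1^p-x_1)\ge0$.} For $n=3$ we have $D_0(5/2)=4\cdot3^{3/4}-9.5>-0.39$, while $1/x_1=0.4$ and $c(x_1^p-x_1)>0.39$. For $n\ge4$ we use that $(y^q-1)/q$ increases with $q$ to get
\[
\frac{D_0(3)}n=\frac{(5-4/n)^q-1}q-3+\frac2n\ge\frac54\Big(\Big(5-\frac4n\Big)^{4/5}-1\Big)-3+\frac2n .
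\]
The right side is concave in $1/n\in[0,1/4]$ and exceeds $0.03$ at both endpoints. So $D_0(3)>0$.

\emph{Step 2: $D\ge0$ on $[x_0,x_1]$.} We have $D(1)=D'(1)=0$ and
\[
D''(x)=2(n-2)x^{-3}-qa^q(x-x_0)^{q-2},\qquad D''(1)=2(n-2)-qa^2>0 .
\]
The function $(x-x_0)^{2-q}x^{-3}$ first increases and then decreases. Hence $\{D''>0\}$ is an interval containing $1$, and $D\ge0$ on it. On either side of this interval $D$ is concave. The claim follows, since $D(x_0)=n-1-nx_0>0$ and $D(x_1)\ge0$.

\emph{Step 3: $D\ge-cW$ on $(x_1,\infty)$.} By Step 1, it is enough that $D_0(x)+c(x^p-x)$ be increasing. Its derivative is at least
\[
2(n-1)(ax)^{-\frac1{n+1}}+cp\,x^{\frac{n-1}{n+1}}-n-c\ \ge\ n\big(2^{n-1}a^{1-p}pc\big)^{1/n}-n-c,
\]
by AM--GM. So we need $2^{n-1}a^{1-p}pc\ge(1+c/n)^n$. For $n=3$, the left side exceeds $1.4$ and the right side is less than $1.3$. For $n\ge4$, the right side is less than $e^{1/8}<1.14$. The left side exceeds $1.25$ for $n=4$. For $n\ge5$ it is at least $2^{n-2}/n\ge1.6$, because $a^{p-1}\le2^{p-1}\le p$.

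\emph{Step 4: proof of \eqref{eq:pair}.} Let $x\ge y$ be the values $\rho(\pm\xi)$. If $y\ge x_0$, the left side of \eqref{eq:pair} is $D(x)+D(y)$, and Steps 2 and 3 apply. If $y<x_0$, then $W(y)=0$ and the left side is
\[
(n+1)\big(a(x-y)\big)^q+(2n-2)\frac yx-n(x+y).
\]
This is concave in $y\in[0,\min\{x,x_0\}]$, so we only check the endpoints. At $y=0$ it is non-negative if $x\le1$, and at least $D(x)$ if $x\ge1$. At $y=x_0\le x$ it equals $D(x)+D(x_0)$. At $y=x\le x_0$ it equals $2n-2-2nx>0$. In each case it is at least $-cW(x)$.
\end{proof}

\begin{lemma}\label{l:second}
We have $\E\rho^p\le\vartheta^{-2}$ and $b\,\E W(\rho)\le(1-k)(V-1)+k(\E\rho-1)$.
\end{lemma}

\begin{proof}
Consider the measure $d\nu=|\s|^{-1}h(N_K)\,d\Ha$ on $\partial K$, whose mass is $V$. By (D) and the equation, $\gamma^2\nu$ is a probability measure whose image under $N_K$ is $\sigma$. We regard functions on $\s$ as functions on $\partial K$ through $N_K$, and we extend the symbol $\E$ to integrals with respect to $\gamma^2\nu$. Put $s=1/\gamma$. Then $\E[s^2f]\le\int f\,d\nu$ for $f\ge0$, and (D) gives
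\begin{equation}\label{eq:s}
\E s^2\le V,\qquad\E[s\rho]\ge1,\qquad s^k\ge\vartheta .
\end{equation}

\emph{Step 1: a centered measure on $\partial K$.} Extend $\rho$ as a $(-1)$-homogeneous function. On the sphere, $\nabla\rho=\nabla_{\s}\rho-\rho\,\xi$, and integration by parts gives $\E\nabla_{\s}\rho=(n-1)\E[\rho\,\xi]$. Since $h$ is differentiable $\sigma$-almost everywhere, $x=\nabla h(N_K(x))$ for $\gamma^2\nu$-almost every $x\in\partial K$. Therefore
\begin{equation}\label{eq:dual}
\E[\rho^2x]=-\E\nabla\rho=(2-n)\,\E[\rho\,\xi]=0 .
\end{equation}

\emph{Step 2: the polar body.} Let $\eta$ be the Santal\'o point of $K^\circ$, and put $\ell(x)=1-\eta\cdot x>0$ on $K$. The boundary of $(K^\circ-\eta)^\circ$ is $\{x/\ell(x):x\in\partial K\}$, so $r((K^\circ-\eta)^\circ)^n=\int\ell^{-n}d\nu$. Thus \eqref{eq:BS} for $K^\circ$ gives $\E[s^2\ell^{-n}]\le1/\E\rho^n$. By \eqref{eq:dual}, $\E[\rho^2\ell]=\E\rho^2$. H\"older's inequality now yields
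\[
\E[s^k\rho^p]\le\big(\E[\rho^2\ell]\big)^q\big(\E[s^2\ell^{-n}]\big)^{1-q}\le\Big(\frac{\|\rho\|_2^2}{\|\rho\|_n}\Big)^q\le\|\rho\|_{n/(n-1)}^q ,
\]
with norms taken in $L^j(\sigma)$. As $n\ge3$, we have $n/(n-1)\le p$, and so
\[
\E[s^k\rho^p]\le(\E\rho^p)^{1/2}\le\tfrac12(1+\E\rho^p).
\]
The first inequality and $s^k\ge\vartheta$ give $\E\rho^p\le\vartheta^{-2}$. Now define
\[
G(\rho,s)=(2s^k-1)\rho^p-2s\rho+k\rho+(1-k)s^2 .
\]
The last estimate and \eqref{eq:s} give $\E G\le(1-k)(V-1)+k(\E\rho-1)$. It remains to show that $G(\rho,s)\ge bW(\rho)$ for all $\rho>0$ and all $s\ge s_0:=\vartheta^{1/k}$.

\emph{Step 3: the pointwise inequality.} With $w=s/\rho$,
\[
\partial_sG=2\rho\,\big(kw^{k-1}+(1-k)w-1\big).
\]
The bracket is convex in $w$, positive near $0$, and vanishes at $w=1$ with positive slope. So $G(\rho,\cdot)$ increases, then decreases until $s=\rho$, and then increases again. We therefore need only consider $s=\rho$ and $s=s_0$.

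Let $n=3$ and $t=\sqrt\rho$, so that $b(\rho^p-\rho)=(t^3-t^2)/4$. Then $G(\rho,\rho)=t^2(t-1)^2/2$. This is non-negative, and it is at least $(t^3-t^2)/4$ for $t\ge3/2$. Moreover, $G(\rho,s_0)\ge0.3t^3-0.345t^2+0.089$. For $A,B>0$, the minimum of $At^3-Bt^2$ over $t\ge0$ is $-4B^3/(27A^2)$. Hence
\[
G(\rho,s_0)\ge0.089-0.068>0,\qquad G(\rho,s_0)-\tfrac14(t^3-t^2)\ge0.089-0.051>0 .
\]

Let $n\ge4$ and $y=\rho^{1-k}$. Since $\rho=y\cdot y^{k/(1-k)}\ge y\big(1+\frac k{1-k}\log y\big)$,
\[
G(\rho,\rho)=\rho\big((1-k)\rho-y+k\big)\ge k\rho\,(y\log y-y+1)\ge0 .
\]
If $\rho>3$, then $y>3^{3/5}>1.9$. In that range $y\log y-y+1\ge(y-1)/3$, by convexity and evaluation at $1.9$. Hence $G(\rho,\rho)\ge bW(\rho)$. Next,
\[
G(\rho,s_0)=\tfrac17\rho^p-(2s_0-k)\rho+(1-k)s_0^2 .
\]
Here $k\le2/5$ and $s_0/k=\frac{n+1}2(4/7)^{(n+1)/2}\le2/3$. Thus $2s_0-k\le s_0/2\le k/3<1/7$. For $\rho\ge1$ we get $G(\rho,s_0)\ge(\rho^p-\rho)/7\ge bW(\rho)$. For $\rho<1$ we get $G(\rho,s_0)\ge\frac17\rho^2-\frac12s_0\rho+\frac35s_0^2\ge0$.
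\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:rigid}]
It remains to prove \eqref{eq:goal} for $n\ge3$. Put $A=1-1/V\ge0$ and $B=\E\rho-1\ge0$. Since $W(x)\le x^p-x+1/4$ for all $x>0$, Lemma~\ref{l:second} gives $\E W(\rho)\le X:=\vartheta^{-2}-3/4$. Our constants satisfy
\begin{equation}\label{eq:const}
c\,\Big(\frac{1-k}b+X\Big)<1,\qquad\frac{ck}b<n .
\end{equation}
Indeed, the first quantity is less than $0.98$ for $n=3$, and it equals $\frac34+\frac{13}{32n}$ for $n\ge4$. The second is less than $1$. By Lemma~\ref{l:first}, $A\le cX<1$, so $V-1=A/(1-A)\le A/(1-cX)$. The two lemmas together now give
\[
A+nB\le\frac{c(1-k)}{b(1-cX)}\,A+\frac{ck}b\,B .
\]
By \eqref{eq:const}, this forces $A=B=0$. Thus $V=1$.
\end{proof}

\section{Variational Rolling Stones}\label{sec:flow}

We now prove Theorem~\ref{t:flow}, assuming as we may that $R(K_0)=1$. By (B), a bounded family of convex bodies on which $R$ is bounded away from zero is relatively compact among convex bodies. Since $R$ is continuous and strictly increasing, every solution is continuous in $t$.

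We first record a chain rule. Let $(M_t)$ be any decreasing family of convex bodies. By \eqref{eq:mink},
\[
\int(h_{M_t}-h_{M_{t+\varepsilon}})\,d\mu_{M_t}\le1-\frac{R(M_{t+\varepsilon})}{R(M_t)} .
\]
Dividing by $\varepsilon$ and applying Fatou's lemma, we obtain
\begin{equation}\label{eq:chain}
\frac d{dt}\log R(M_t)\le\E\big[m_{M_t}\,\partial_th_{M_t}\big]\qquad\text{for a.e. }t .
\end{equation}

\subsection{Existence}
Up to rescaling, we use the implicit time step introduced in \cite{CF2} for symmetric bodies.

\begin{lemma}\label{l:step}
For every convex body $K$ and every $\delta>0$ there is a convex body $L\subset K$ with $R(L)=e^{-\delta}R(K)$ and $\mu_L\ge\delta\,(h_K-h_L)^{-1}\sigma$.
\end{lemma}

\begin{proof}
Maximize $\E\log(h_K-h_L)$ over the compact set of bodies $L\subset K$ with $R(L)\ge e^{-\delta}R(K)$. This functional is upper semicontinuous, and it is finite at a dilate of $K$ about an interior point. So there is a maximizer $L$, and $g=h_K-h_L>0$ almost everywhere. We have $R(L)=e^{-\delta}R(K)$, since otherwise we could shrink $L$. By \eqref{eq:mink}, $\int g\,d\mu_L\ge e^\delta-1\ge\delta$.

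Place the origin in $\operatorname{int}L$. Let $f\ge0$ be continuous and let $\beta>\delta^{-1}\int f\,d\mu_L$. For small $\varepsilon>0$, the body $L_\varepsilon=[h_L+\varepsilon(\beta g-f)]$ satisfies
\[
h_K-h_{L_\varepsilon}\ge(1-\varepsilon\beta)g+\varepsilon f\ge0,
\]
and $R(L_\varepsilon)\ge R(L)$ by (C). Maximality gives $\E\log(1-\varepsilon\beta+\varepsilon f/g)\le0$. Dividing by $\varepsilon$ and using Fatou's lemma, we find $\E[f/g]\le\beta$. Hence $\delta\,\E[f/g]\le\int f\,d\mu_L$.
\end{proof}

Iterate the lemma from $L_0=K_0$ to obtain $L_0\supset L_1\supset\cdots$, and set $K_t^\delta=L_{\lceil t/\delta\rceil}$. Along a sequence $\delta\to0$, the bodies $K^\delta_t$ converge for every rational $t$ to a body $K_t$ with $R(K_t)=e^{-t}$. At any time, the one-sided limits of this family are nested and have the same value of $R$, so they coincide. Thus $K_t^\delta\to K_t$ for all $t\ge0$, where $(K_t)$ is decreasing and $R(K_t)=e^{-t}$.

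Let $f\ge0$ be continuous, let $a>0$, and put $g_j=h_{L_j}-h_{L_{j+1}}$. Since $ag_j+\delta^2/(ag_j)\ge2\delta$, Lemma~\ref{l:step} gives
\[
a\,\E[fg_j]+\frac\delta a\int f\,d\mu_{L_{j+1}}\ge2\delta\,\E f .
\]
Sum over $j$ and let $\delta\to0$. By the weak continuity in (C), for $t_1<t_2$,
\[
a\,\E\big[f\,(h_{K_{t_1}}-h_{K_{t_2}})\big]+\frac1a\int_{t_1}^{t_2}\!\!\int f\,d\mu_{K_t}\,dt\ge2(t_2-t_1)\,\E f .
\]
This is an inequality between measures on $(0,\infty)\times\s$. Take their absolutely continuous parts with respect to $dt\otimes\sigma$, and write $v=-\partial_th_{K_t}$. We get $av+m_{K_t}/a\ge2$ almost everywhere, simultaneously for all rational $a>0$. Hence $v\,m_{K_t}\ge1$ almost everywhere. On the other hand, \eqref{eq:chain} gives $\E[v\,m_{K_t}]\le1$ for almost every $t$. Therefore $v\,m_{K_t}=1$ almost everywhere, which is \eqref{eq:weak}.

\subsection{Uniqueness}
Let $(K_t)$ and $(L_t)$ be solutions with $K_0=L_0$. Put $M_t=\operatorname{conv}(K_t\cup L_t)$, so that $h_{M_t}=\max\{h_{K_t},h_{L_t}\}$. The function $\delta(t)=t+\log R(M_t)$ is continuous and non-negative, and $\delta(0)=0$. Consider a bounded interval $[0,T]$ on which $\delta\le1/3$.

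Almost everywhere on $\{(t,\xi):h_{M_t}(\xi)=h_{K_t}(\xi)\}$ we have $\partial_th_{M_t}=\partial_th_{K_t}$. On this set, (E) and \eqref{eq:weak} give
\[
m_{M_t}\,\partial_th_{M_t}\le-\big(1+C\delta\log(1/\delta)\big)^{-1}\le-1+C\delta\log(1/\delta).
\]
The same holds where $h_{M_t}=h_{L_t}$, and hence almost everywhere. Since $\log R(M_t)$ is non-increasing, its increments are at most the integrals of its derivative. Thus \eqref{eq:chain} yields
\[
\delta(t)\le C\int_0^t\delta(s)\log(1/\delta(s))\,ds .
\]
Osgood's lemma gives $\delta=0$ on $[0,T]$, and then for all times by continuity. As $R$ is strictly increasing, $K_t=M_t=L_t$. In particular, the time discretization converges without passing to a subsequence.

\subsection{The ultimate shape}
We use Firey's entropy with a variable base point, as in \cite{GN}. For $z\in K_t$ let
\[
\Phi_z(t)=t+\E\log h_{K_t-z},\qquad w_t=h_{K_t-z}\,m_{K_t}.
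\]
By \eqref{eq:mink}, $\E w_t\le1$. The Cauchy--Schwarz inequality then gives
\[
\E[1/w_t]-1\ge\E\big[(w_t-1)^2/w_t\big]\ge\big(\E|w_t-1|\big)^2 .
\]
For each $\xi$, the function $t\mapsto\log h_{K_t-z}(\xi)$ is non-increasing, and by \eqref{eq:weak} its derivative is $-1/w_t(\xi)$ for almost every $(t,\xi)$. Hence, if $t_1<t_2$, $z\in K_{t_2}$, and $\Phi_z(t_2)>-\infty$,
\begin{equation}\label{eq:entropy}
\Phi_z(t_1)-\Phi_z(t_2)\ge\int_{t_1}^{t_2}\big(\E|w_t-1|\big)^2dt\ge0 .
\end{equation}

Let $z$ be the midpoint of a diameter of $K_t$. Then
\[
t+\log\frac{\operatorname{diam}K_t}2+\E\log|\xi_1|\le\Phi_z(t)\le\Phi_z(0)\le\log\operatorname{diam}K_0 .
\]
So $\operatorname{diam}K_t\le Ce^{-t}$, and $K_t$ shrinks to a point, which we take as the origin. The bodies $\widetilde K_t=e^tK_t$ contain the origin, satisfy $R(\widetilde K_t)=1$, and form a relatively compact family.

Let $z_t$ be the Santal\'o point of $K_t$. For $s\le t$, \eqref{eq:entropy}, Jensen's inequality, \eqref{eq:BS}, and (B) give
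\begin{equation}\label{eq:sandwich}
0\le\log r(\widetilde K_t)\le\Phi_{z_t}(t)\le\Phi_{z_t}(s)\le\log\E h_{\widetilde K_s}.
\end{equation}
As $t\to\infty$ we have $z_t\to0$, so Fatou's lemma gives $\Phi_0(s)\ge0$ for every $s$. By \eqref{eq:entropy} with $z=0$, there are times $t_j\to\infty$ with $\E|w_{t_j}-1|\to0$. The probability measure $h_{\widetilde K_t}\mu_{\widetilde K_t}=h_{K_t}\mu_{K_t}$ has absolutely continuous part $w_t\,\sigma$. It therefore tends to $\sigma$ along $(t_j)$. After passing to a subsequence, $\widetilde K_{t_j}\to L$, where $0\in L$, $R(L)=1$, and $h_L\mu_L=\sigma$ by (C). Theorem~\ref{t:rigid} shows that $L=\B$.

Taking $s=t_j$ in \eqref{eq:sandwich}, we now see that $r(\widetilde K_t)\to1$ as $t\to\infty$. By (B), every limit point of $(\widetilde K_t)$ is a unit ball $\B+x$. Since $\Phi_0\ge0$, Fatou's lemma gives $\E\log(1+x\cdot\xi)\ge0$, and Jensen's inequality forces $x=0$. Hence $\widetilde K_t\to\B$. This completes the proofs of Theorems~\ref{t:flow} and~\ref{t:main}.\qed

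\section{Remarks on Regularity and Capacity}\label{sec:rem}

We have not proved that solutions become smooth, and our convergence is in the Hausdorff metric. For smooth, positively curved, symmetric bodies and $\F=\tau$, uniqueness identifies our solution with the smooth one of \cite{CF3}. It would be interesting to extend the estimates of that paper to the present setting.

The proofs of existence and uniqueness do not use the rotation invariance of $\sigma$. They apply without change when $\sigma$ is replaced by any probability measure with a positive continuous density. This covers the weighted flows of \cite{LU,CF2}, after a change of time.

Newtonian capacity, the third functional considered in \cite{CF1}, lies outside our framework. For it, inequality (B) is reversed, and the boundary gradient in (D) is unbounded near edges. A related geometric question is whether Lemma~\ref{l:plane} holds in every dimension. The proof of Lemma~\ref{l:first} uses only the condition $\E[\rho\,\xi]=0$, so the answer is yes for bodies with $\max\rho\le x_1\E\rho$. A positive answer in general would remove property (D) from Theorem~\ref{t:main}.

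\end{document}
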